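\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\E}{{\mathbb E}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\measure}{\text{measure}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cP}{{\mathcal P}}

\begin{document}
\title[Hardness of scheduling independent random jobs]
{Hardness of Approximating the Expected Total Completion Time
of Independent Random Jobs on Identical Machines}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Stochastic scheduling, independent random variables,
order statistics, hardness of approximation}
\subjclass{90B36, 68Q17, 60G50}

\begin{abstract}
\noindent
Suppose that $n$ jobs with independent random lengths of known
distribution are to be run on identical machines, so as to minimize the
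expected sum of the completion times.
We show that, unless the Exponential Time Hypothesis fails, the optimum
over adaptive policies cannot be approximated within a factor
$\exp(c\sqrt{\log\log n})$, even in quasi-polynomial time.
Under this hypothesis, the question whether the problem has a constant
factor approximation therefore has a negative answer.
Moseley, Pruhs, Uetz and Zhou recently proved that exact computation is
hard, while Hwang found a quasi-polynomial time approximation scheme for
Bernoulli jobs.
\end{abstract}

\maketitle

\section{Introduction}

Moseley, Pruhs, Uetz and Zhou \cite{mpuz} have recently studied the
complexity of a classical scheduling problem.
There are $m$ identical machines and $n$ jobs, whose lengths
$X_1$, $X_2,\dots,$\ $X_n$ are independent non-negative random variables
with known distributions.
A job that has been started occupies its machine until it finishes.
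A {\bf policy} decides when to start each job, using what it has observed
so far, and it may leave machines idle.
As usual, a job of length zero needs a free machine, and is seen to
finish at once.
If $C_j$ is the time at which job $j$ finishes, the quantity of interest is
\[
   \OPT = \inf \sum_{j=1}^n \E C_j ,
\]
the infimum being over all policies.
They proved that computing $\OPT$ exactly is \#P-hard.

This does not decide whether the problem can be approximated within a
constant factor for arbitrary distributions.
That question has been open since the work of M\"ohring, Schulz and Uetz
\cite{msu}, and is discussed in \cite{efmm}, \cite{gmz} and \cite{ahsu}.

The known positive results are these.
On one machine it is optimal to order the jobs by their means
\cite{rothkopf}.
If $\Delta$ bounds the squared coefficients of variation, then the factor
$O(1+\Delta)$ is obtained in \cite{msu}, and this has just been improved
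to $O(1+\sqrt\Delta)$ by von Aspern, Schulz and Vairo \cite{asv}.
For arbitrary distributions, Im, Moseley and Pruhs \cite{imp} obtained
$O(\log^2 n + m\log n)$.
Progress has been faster for Bernoulli jobs, which take only one non-zero
value.
Gupta, Moseley and Zhou \cite{gmz} reached $\sqrt m\,(\log n)^{O(1)}$,
Antoniadis, Hoeksma, Schewior and Uetz \cite{ahsu} reached $O(\log n)$ in
quasi-polynomial time, and Hwang \cite{hwang} gave a quasi-polynomial time
approximation scheme.
There are lower bounds for restricted kinds of policy \cite{efmm},
\cite{hwang}, but we know of no published hardness of approximation for
the problem itself.

We will prove that arbitrary distributions behave quite differently from
Bernoulli ones.

\begin{thm}
\label{t main}
There are constants $c,C>0$, and a deterministic algorithm which, given a
3-CNF formula $\phi$ of sufficiently large length $N$, produces in time
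$\exp\exp(C(\log\log N)^4)$ an integer $K\ge1$ and a scheduling problem
with $n\ge N$ jobs, such that
\begin{align*}
   \OPT &\le K && \text{if $\phi$ is satisfiable,} \\
   \OPT &\ge \exp(c\sqrt{\log\log n})\,K && \text{otherwise.}
\end{align*}
There are at most $\log n$ machines, and each $X_j$ takes at most $\log n$
values, all of them integers in $[0,n]$.
\end{thm}

The running time here is $2^{N^{o(1)}}$, and so is any quasi-polynomial
function of it.
Thus a constant factor approximation to $\OPT$ in quasi-polynomial time
would contradict the Exponential Time Hypothesis \cite{ip}.

Our starting point is Montgomery-Smith's study \cite{ms} of the
non-increasing rearrangement $(X^*_i)$ of an independent sequence by means
of its {\bf disjunctification}, the function $Y$ with
$\measure\{Y>t\} = \sum_j \Pr(X_j>t)$.
The upper estimate in that paper rests upon
\begin{equation}
\label{e order}
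   \Pr(X^*_m > t) \le \sum_{|S|=m} \prod_{j\in S} \Pr(X_j>t)
   \le \frac{(\measure\{Y>t\})^m}{m!} ,
\end{equation}
which is used there to prove an inequality of van Zuijlen \cite{vz} and of
Marcus and Pisier \cite{mp}.
Now a job must wait at least as long as the $m$th longest of the jobs
started before it.
When $Y$ has small support, this is essentially the whole of the expected
wait, and the first inequality in (\ref{e order}) is nearly an equality.
So each level $t$ contributes a product weight on sets of $m$ jobs.
We will see that widely separated levels can be given unrelated weights,
and that a policy cannot afford to find out which level it is facing.
This turns scheduling into a search problem with many hidden scenarios,
and we use the scenarios to enforce the rules of an interactive proof.

The idea of encoding a game in a stochastic optimization problem is due to
Papadimitriou \cite{papadimitriou}, and was used for hardness of
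approximation in \cite{cfls}.
Our game borrows the treatment of multilinear polynomials one variable at
a time from \cite{lfkn} and \cite{bfl}, and the use of random linear
combinations to shorten a committed string from \cite{ligero} and
\cite{fri}.
The identification of a scenario by the graph of a polynomial comes from
the codes of Kautz and Singleton \cite{ks}.

The final section deduces that good policies, and not merely the value of
$\OPT$, are hard to compute.

\section{Proof of the Main Theorem}

Below, $c$ and $C$ are positive absolute constants that may change from
line to line, and the parameter $d$ is always sufficiently large.
We use without comment Chernoff's bound: a Poisson or binomial variable of
mean $\lambda$ differs from $\lambda$ by $\delta\lambda$ or more with
probability at most $2e^{-\delta^2\lambda/3}$, for $0<\delta\le1$.

Suppose that an unknown subset of $n$ items is marked.
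A {\bf search} inspects all the items one at a time, each choice being
determined by which of the previous items were marked.
When the marked set is $S$, let $W(S)$ be the number of items inspected
after the last marked one.
Given numbers $a_{j\tau}\ge0$ and positive integers $c_\tau$, for
$1\le j\le n$ and $1\le\tau\le L$, put
\begin{equation}
\label{e V}
   V = \min \sum_{\tau=1}^L c_\tau \sum_{|S|=m} W(S)
   \prod_{j\in S} a_{j\tau} ,
\end{equation}
the minimum being over all searches.

\begin{lemma}
\label{l search}
Let $m\ge2$, and let $B\ge2$ be an integer with $\sum_\tau c_\tau\le B$ and
$\sum_{j,\tau} a_{j\tau}\le B$.
Put
\[
   \epsilon = B^{-m-4}, \qquad \epsilon_\tau = \epsilon^{mL+\tau}, \qquad
   t_\tau = c_\tau \epsilon_\tau^{-m} .
\]
Let $X_j$ equal $t_\tau$ with probability $\epsilon_\tau a_{j\tau}$ for each
$\tau$, and zero otherwise.
Then on $m$ machines, $V/2 \le \OPT \le V + n + t_L$.
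\end{lemma}

\begin{proof}
Note that $t_1<t_2<\dots<t_L$.
Call $j$ marked if $X_j>0$, and write $b_j = \sum_\tau a_{j\tau}$.
The expected number of marked jobs is at most $\epsilon B\le1/2$, and so
$\sum_j\E X_j\le t_L$.

For the upper bound, start the jobs one by one at time zero, following an
optimal search, until $m$ marked jobs are running.
Thereafter start a job whenever a machine is free.
Let $S$ be the marked set.
If $|S|<m$, no job waits.
If $|S|=m$, the total wait is $W(S)\min_{j\in S}X_j$.
If $|S|>m$, then some machine receives none of the $m-1$ longest jobs, so
each job waits at most
\[
   \sum_{i\ge m} X_i^* \le \sum_{S'\subset S,\ |S'|=m} \min_{j\in S'} X_j .
\]
By independence, the expected total wait is therefore at most
\[
   \sum_{|S|=m} (W(S) + n\epsilon B)\, \E\min_{j\in S} X_j .
\]
Separating the levels, we have
\begin{align*}
   \E\min_{j\in S} X_j
   &\le \sum_\tau t_\tau \prod_{j\in S}\Pr(X_j\ge t_\tau)
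   \le \sum_\tau c_\tau \prod_{j\in S}(a_{j\tau}+\epsilon b_j) \\
   &\le \sum_\tau c_\tau \prod_{j\in S} a_{j\tau}
   + 2m\epsilon B\prod_{j\in S} b_j .
\end{align*}
As in (\ref{e order}), $\sum_{|S|=m}\prod_{j\in S}b_j\le B^m/m!$.
Thus the expected total wait is at most
$V + 2n\epsilon B^{m+1} + 2n\epsilon B^{m+2}\le V+n$.

For the lower bound, take any policy.
By conditioning on its random choices we may suppose it deterministic.
Before time $t_1$ no marked job finishes, so the policy learns only which
of the started jobs are marked.
The order in which it starts jobs before $t_1$ is thus the beginning of a
search, which we complete by taking the other jobs in numerical order.
We compare the terms of (\ref{e V}) for this search with the cost of the
policy on disjoint events.

Let $|S|=m$, and suppose that when $S$ is the marked set, all of $S$ is
started before $t_1$.
With probability at least
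$\frac12\epsilon_\tau^m\prod_{j\in S}a_{j\tau}$, the marked set is $S$ and
all its members have length $t_\tau$.
Then $W(S)$ jobs wait at least $t_\tau$.
This accounts for half of the term indexed by $(\tau,S)$.

For each remaining $S$, let $S'$ be the part of $S$ that is started before
$t_1$, so that $|S'|<m$.
Before $t_1$ the policy behaves just as it does when the marked set is
$S'$.
If it then leaves $u(S')$ jobs unstarted, we have $W(S)\le u(S')$.
So the terms belonging to a given $S'$ add up to at most
$B^{m+1}u(S')\prod_{j\in S'}b_j$.
On the other hand, the marked set is $S'$ with probability at least
$\frac12\epsilon_L^{m-1}\prod_{j\in S'}b_j$, and then the cost is at least
$t_1u(S')$.
Since $t_1\epsilon_L^{m-1}\ge\epsilon^{-m-L}\ge B^{m+1}$, this accounts for
half of these terms too.
\end{proof}

It helps to read (\ref{e V}) probabilistically.
In {\bf scenario} $\tau$, let the items independently receive Poisson
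numbers of {\bf points}, with means $a_{j\tau}$, and call an item marked if
it has a point.
Let $\cE$ be the event that there are exactly $m$ points, all in different
items.
With $\lambda_\tau=\sum_j a_{j\tau}$, and $\E_\tau$ denoting expectation in
scenario $\tau$,
\begin{equation}
\label{e poisson}
   V = \min\sum_\tau c_\tau e^{\lambda_\tau}\,\E_\tau(W 1_\cE) .
\end{equation}
We will often use that, given the history of a search up to a stopping
time, the uninspected items still have their original independent
distributions.

Next we describe the games that a search will be made to play.
A {\bf game} has some {\bf regions}, each with a finite set of
{\bf places} and an integer {\bf mass}.
All the places of a region hold the same number of items.
These items receive independent Poisson numbers of points, with equal
means adding up to the mass.
There is one player, who inspects items one at a time, and between
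inspections sets bits $y_1$, $y_2,\dots,$\ $y_b$, in this order.
Each region is {\bf opened} by the setting of a specified bit.
Some bits $y_i$ have a {\bf witness set} $Z_i$, which is a set of places.
Put $\theta=1/100$.
There are two rules.
\begin{itemize}
\item Until a region is opened, the fraction of its items that have been
inspected must be less than $\theta$.
\item A bit with a witness set may be set to $1$ only if a point has
already been found in that set.
\end{itemize}
The player wins by obeying the rules and setting the bits so as to satisfy
a specified 3-CNF formula $\Phi$.

We need the following form of the PCP theorem, due to H{\aa}stad
\cite{hastad}.

\begin{thm}
\label{t pcp}
A 3-CNF formula $\phi$ can be converted in polynomial time into a 3-CNF
formula $\psi$, such that if $\phi$ is satisfiable then so is $\psi$, and
otherwise every assignment falsifies at least a tenth of the clauses of
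$\psi$.
\end{thm}

\begin{lemma}
\label{l game}
Let $\psi$ be as in Theorem~\ref{t pcp}, with at most $2^d$ variables and
clauses.
In time $\exp(d^{O(1)})$ one can construct a game with $d^{O(1)}$ regions
and bits, and with masses between $d$ and $d^{O(1)}$, such that the
following hold however many items the places contain.
\begin{enumerate}
\item[(i)] If $\psi$ is satisfiable, then some deterministic strategy wins
with probability at least $1-e^{-cd}$.
Whatever it observes, it sets all the bits and obeys the rules.
Its inspections of an unopened region are confined to a fraction at most
$1/d$ of the places, chosen before its first inspection of that region.
\item[(ii)] Otherwise no strategy, even a randomized one, wins with
probability more than $1/10$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\F$ be the field with $2^d$ elements, and let $\rho$ be the power of
two with $d^{-3}/2<\rho\le d^{-3}$.
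Fix $A,H\subset\F$ with $|A|=d^2$ and $|H|=\rho|\F|$.
For $0\le t\le d$, let $\cP_t$ be the multilinear polynomials over $\F$ in
$x_{t+1},\dots,x_d$, regarded as functions on $\F^d$.
For $g\in\cP_0$ put
\[
   E(g) = \{(x,u,u')\in\F^d\times\F\times\F \colon u g(x)+u'\in H\} .
\]
This set has density $\rho$.
Distinct $g,g'\in\cP_0$ agree on a fraction at most $d2^{-d}\le\rho$ of
$\F^d$, so $E(g)\cap E(g')$ has density at most $2\rho^2$.

For $v,w\in\F^d$ and $\alpha\in A$, write
\[
   [v,w]_\alpha = \sum_{i=1}^d (\alpha^{2i-2}v_i+\alpha^{2i-1}w_i) .
\]
For $f=(f_1,\dots,f_d)\in\cP_{t-1}^d$, write
$f^\alpha=[f|_{x_t=0},f|_{x_t=1}]_\alpha\in\cP_t$.
Vandermonde matrices being invertible, any $2d$ of the values
$[v,w]_\alpha$ determine $v$ and $w$.
Likewise, prescribing $f^\alpha\in\cP_t$ at $2d$ values of $\alpha$ yields
exactly one $f$.

A place will be a pair consisting of a {\bf slot}, of which each region
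has $d^{22}$, and a {\bf label}.
Put $\mu=d^{10}$.
The region $R_0$ has mass $\mu$, and its labels are the clauses of $\psi$,
the variables being indexed by $\{0,1\}^d\subset\F^d$.
For $1\le t\le d$, the region $R_t$ has mass $\mu$ and labels
$\F^d\times\F\times\F$, and the region $D_t$ has mass $2d$ and labels $A$.

A {\bf report} from a region names some of its slots, with one label for
each.
It is encoded as follows.
Write the labels in binary.
For every slot, digit position and digit there is a bit, whose witness set
consists of the places in that slot having that digit in that position.
In a slot that is not named all these bits must be $0$, and in a named slot
exactly one bit for each position must be $1$.
So the player can report a point that has been found.
Conversely, if no slot contains two points, then nothing else can be
reported.

The game maintains a list, initially empty, of {\bf claims}
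$(x,v)\in\F^d\times\F^d$.
We say that $f$ satisfies such a claim if $f(x)=v$.
Round $t$, for $1\le t\le d+1$, proceeds thus.
\begin{enumerate}
\item[(a)] If $t\le d$, the player gives an early report from $R_t$.
If $t=d+1$, the player announces a vector $z\in\F^d$.
\item[(b)] $R_{t-1}$ is opened, and the player gives a late report from it.
This must avoid the slots of its early report (which for $R_0$ is empty),
and the two together must name at least $(1-\rho/10)\mu$ slots.
For each label in the late report the player adds a claim.
If $t=1$, this is $(x,v)$, where $x$ is a variable of the clause and
$v_1\in\{0,1\}$ is a value for it that satisfies the clause.
If $t>1$ and the label is $(x,u,u')$, this is $(x,v)$, where
$uv_i+u'\notin H$ for all $i$.
If $t=d+1$, play stops here, and every claim must have $v=z$.
\item[(c)] For every claim $(x,v)$, the player gives $v^0,v^1\in\F^d$ with
$v=(1-x_t)v^0+x_tv^1$.
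\item[(d)] $D_t$ is opened, and the player reports exactly $d$ of its
slots, with labels $\alpha_1,\dots,\alpha_d$.
Every claim $(x,v)$ is replaced by
$(x,([v^0,v^1]_{\alpha_i})_{i=1}^d)$.
\end{enumerate}
Pad the messages to fixed lengths, and let each region be opened by the
last bit of the preceding step.
All the requirements can be checked from the bits alone in time
$d^{O(1)}$.
After appending a bit for each gate of a circuit that checks them, they
are expressed by a 3-CNF formula $\Phi$.

To prove (i), the player enters round $t$ with some $f\in\cP_{t-1}^d$ that
satisfies all the claims.
Initially $f_1$ is the multilinear extension of a satisfying assignment,
and the other components are zero.
In (a) the player inspects the items of $R_t$ with labels in
$\bigcup_{\alpha\in A}E(f^\alpha)$, a set of density at most
$d^2\rho\le1/d$, and reports one point from each slot in which a point was
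found.
In the last round $f$ is constant, and $z=f$.
In (b) the player inspects the rest of $R_{t-1}$, reports one point from
each remaining occupied slot, and takes $v=f(x)$.
In (c), $v^0$ and $v^1$ are the values at $x$ of $f|_{x_t=0}$ and
$f|_{x_t=1}$.
In (d) the player inspects $D_t$, reports from $d$ occupied slots, and
replaces $f$ by $(f^{\alpha_i})_{i=1}^d$.

The claims added in round $t>1$ are legal, because every slot of $R_{t-1}$
with a point in some $E(f_i)$ was named in the early report.
So the only danger is that some $R_t$ has fewer than $(1-\rho/10)\mu$
occupied slots, or some $D_t$ fewer than $d$.
In that case the player sets all remaining bits to $0$.
These counts are binomial, with means at least $\mu-1$ and $2d-1$, and (i)
follows.

Now we prove (ii), for a strategy that obeys the rules or resigns.
We will discard $O(d)$ events of total probability $o(1)$.
First discard the events that some slot has two points, or that some $R_t$
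has more than $(1+\rho/10)\mu$ points.
Then in a winning play,
\begin{equation}
\label{e omit}
   \text{the reports from $R_t$ omit at most $\rho\mu/5$ of its points.}
\end{equation}

For $1\le t\le d$, call $g\in\cP_t$ {\bf covered} once at least half of the
items of $R_t$ with labels in $E(g)$ have been inspected.
If $\ell$ polynomials are covered before $R_t$ is opened, then the
Cauchy--Schwarz inequality, applied to the sum of the indicators of their
sets $E(g)$, gives
\[
   (\ell\rho/2)^2 \le \theta(\ell\rho+2\ell^2\rho^2) .
\]
Hence $\ell\le1/\rho$.
Let $\Lambda_t$ be the set of polynomials that are covered at the end of
step (a) of round $t$, and let
\[
   \Gamma_t = \{f\in\cP_{t-1}^d \colon
   f^\alpha\in\Lambda_t \text{ for at least $2d$ values of $\alpha$}\} .
\]
Put $\Gamma_{d+1}=\{z\}$.
Then $|\Gamma_t|\le(d^2/\rho)^{2d}\le e^{d^2}$, and $\Gamma_t$ is determined
at the moment that $R_{t-1}$ is opened.
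We show by induction that in a winning play, outside the discarded events,
\begin{equation}
\label{e doomed}
   \text{no $f\in\Gamma_t$ satisfies all the claims after step (b) of
   round $t$.}
\end{equation}
For $t=d+1$ this contradicts the last requirement of the game, and so
proves (ii).

Let $f\in\Gamma_1$, and call the variable $x$ true if $f_1(x)=1$.
When $R_0$ is opened, the uninspected items whose clauses are falsified by
this assignment have mass at least $(\frac1{10}-\theta)\mu$.
Except with probability $e^{d^2}e^{-c\mu}$, they contain more than
$\rho\mu/5$ points for every $f\in\Gamma_1$.
By (\ref{e omit}) one of these is reported, and $f$ fails the resulting
claim.
This is (\ref{e doomed}) for $t=1$.

Assume (\ref{e doomed}) for some $t\le d$.
At the end of step (c), call $\alpha\in A$ {\bf lucky} if there is a
$g\in\Lambda_t$ such that $g(x)=[v^0,v^1]_\alpha$ for every claim.
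If there were $2d$ lucky values, interpolating their polynomials would give
an $f\in\Gamma_t$ with $f|_{x_t=0}(x)=v^0$ and $f|_{x_t=1}(x)=v^1$ for every
claim.
Then $f(x)=v$ for every claim, which is impossible.
So there are fewer than $2d$ lucky values, and the items of $D_t$ with lucky
labels have mass at most $4$.
Except with probability $e^{-cd}$, fewer than $d/2$ points are found in
$D_t$ before it is opened, and fewer than $d/2$ of its other points have
lucky labels.
Thus some $\alpha_i$ is not lucky.
Consequently every $f\in\Gamma_{t+1}$ with $f_i\in\Lambda_t$ fails one of
the claims produced by step (d).

It remains to deal with those $f\in\Gamma_{t+1}$ for which
$f_i\notin\Lambda_t$.
Keep a list, entering each $g\in\cP_t$ at the moment it becomes covered,
provided that $R_t$ is still unopened.
When $R_t$ is opened, enter also those components of members of
$\Gamma_{t+1}$ that are not yet listed.
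The list has at most $1/\rho+de^{d^2}$ entries, each made at a stopping
time.
When $g$ is entered, the uninspected items with labels in $E(g)$ have mass
at least $0.4\rho\mu$.
So they contain at least $\rho\mu/4$ points, except with conditional
probability $e^{-c\rho\mu}$.
Since $\rho\mu\ge d^7/2$, we may discard the event that this fails for any
entry.
Now $f_i$ was entered after the early report from $R_t$, so these
$\rho\mu/4$ points are not in that report.
By (\ref{e omit}), one of them is in the late report, with label
$(x,u,u')$ say.
Its claim has $uv_i+u'\notin H$, whereas $uf_i(x)+u'\in H$.
So $f$ fails this claim, and the induction is complete.
\end{proof}

A search is free to inspect the items in any order.
The next lemma supplies scenarios which make it expensive to depart from a
winning play of the game.

\begin{lemma}
\label{l enforce}
Let $\psi$ be as in Lemma~\ref{l game}, and let $k=\lceil(\log d)^2\rceil$.
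There are integers $d\le m\le d^{O(1)}$, $q=e^{O(k)}$, $L=e^{O(k^2)}$ and
$\nu_0\le\exp(d^{O(1)})$, and numbers $1/L\le\pi_\tau\le q$ and
$\lambda_\tau\le2m$, with the following property.
For every multiple $\nu$ of $\nu_0$, there are $n$ items, where
$\nu\le n\le q^2\nu$, and rational $a_{j\tau}\ge0$ with
$\sum_ja_{j\tau}=\lambda_\tau$, such that
\[
   U = \min\sum_{\tau=1}^L\pi_\tau\,\E_\tau(W1_\cE)
\]
is at most $d^C\nu$ if $\psi$ is satisfiable, and at least
$e^kd^{-C}\nu$ otherwise.
The construction takes time polynomial in $n$ and $\exp(d^{O(1)})$.
\end{lemma}

\begin{proof}
Fix an integer $M\ge1000$ so large that, with
$\gamma=16\lceil\log(1+M)\rceil$,
\begin{equation}
\label{e M}
   (\theta M/4)^h e^{-2\theta\gamma} \ge e\,(1+M)^{h-1}
   \qquad (h=1,2,3) .
\end{equation}
This is possible because $32\theta<1$.
Put $\kappa=\gamma k$, $q=2^{5kM}$ and $r=7k$.
Note that $3r\le\kappa/4$, that $d^{O(1)}=e^{o(k)}$, and that $k^2=o(d)$.

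Take the game of Lemma~\ref{l game}.
We form one {\bf block} of items for each region, two blocks $G_i^0$ and
$G_i^1$ for each bit $y_i$, and a final block $F$.
A block consists of $q^2$ {\bf cells}, indexed by $\F_q\times\F_q$, each of
$\nu/q$ items.
In a region, every cell has equally many items from each place.
Outside the blocks there is a set $T$ of $\nu$ further items.
We take $\nu_0$ to be $qm^2$ times the product of the numbers of places in
the regions.

Define {\bf base} means $a_{j0}$, constant on each block and on $T$, as
follows.
A region has the mass that it has in the game, while $G_i^0$, $G_i^1$ and
$T$ each have mass $d$.
Let $m_0$ be the sum of all these masses, put $m=(m_0+2\kappa)^2$, and give
$F$ mass $m-m_0$.
Write $\mu_G$ for the base mass of a block $G$, and $\Pr_0$ for the
probability when the means are $a_{j0}$.

A block is {\bf lit} once a fraction at least $\theta$ of its items have
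been inspected.
A {\bf prohibition} is a triple $(\cA,\cK,Z)$, where $\cA$ and $\cK$ are
disjoint sets of blocks and $Z$ is a set of items.
It is {\bf violated} at a moment when all the blocks of $\cA$ are lit, no
block of $\cK$ is lit, and no point has been found in $Z$.
We use the following $d^{O(1)}$ prohibitions.
\begin{enumerate}
\item[(P1)] $(\{G\},\{G_i^0,G_i^1\},\emptyset)$, where $G$ is
$G_{i+1}^0$ or $G_{i+1}^1$, or a region opened by $y_i$, or is $F$ if
$i=b$.
\item[(P2)] $(\{G_i^1\},\{F\},Z_i)$, for each bit with a witness set.
\item[(P3)] $(\cA,\{F\},\emptyset)$, for each clause of $\Phi$, where $\cA$
consists of the blocks of the bit values that falsify the clause.
\end{enumerate}

A scenario $\tau$ is specified by a prohibition, a set of $k$ cells, called
{\bf havens}, in each block of $\cA$, and a shift $s\in\F_q$.
Apart from the shift there are at most $q^{6k+1}\le q^{r-1}$ choices.
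Assign to them distinct polynomials $p$ over $\F_q$ of degree less than
$r$, with $p(0)=0$.
The {\bf signature} of $\tau$ in a block of $\cK$ is the set of $q$ cells
forming the graph of $p+s$.
Thus $L\le q^r$, and signatures of different scenarios share fewer than $r$
cells.

In scenario $\tau$ the points come from three independent Poisson sources.
There are base points, with the means $a_{j0}$ replaced by zero on $Z$.
There are haven points, with mass $M$ spread evenly over each haven.
Finally there are signature points, with mass $\kappa$ spread evenly over
the signature in each block of $\cK$.
So $\lambda_\tau\le m+3kM+2\kappa\le2m$.
For a prohibition with $|\cA|=h$, put
\[
   \beta = e^{-hkM}(1+M)^{(h-1)k} ,
\]
and give its scenarios equal weights $\pi_\tau$ adding up to $1/\beta$.
Observe that $m^2/q\le\beta\le1$.

\medskip
\emph{The upper bound.}
Suppose that $\psi$ is satisfiable.
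Our search {\bf reserves} a cell as soon as it finds a point there, and
skips the items of reserved cells until the very end.
Subject to this, it follows the strategy of Lemma~\ref{l game}(i), treating
skipped items as unmarked.
To set $y_i$ to a value, it inspects the corresponding block $G_i^0$ or
$G_i^1$.
After the last bit it inspects $F$.

On finishing any block $G_i^0$, $G_i^1$ or $F$, the search checks whether
some scenario has a signature there in which points were found in at least
$3r$ cells.
If so, we say that an {\bf alarm} sounds.
The search then reserves the havens of the first such scenario, and
abandons the game.
After an alarm, or after $F$, it inspects what remains of the blocks, still
reserving and skipping cells as before.
Then it inspects $T$, and last of all the reserved items.

Fix a scenario $\tau$.
We will show that $\E_\tau(W1_\cE)\le C\beta\nu$, which gives the bound on
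$U$ upon summing over the prohibitions.
Say that the search {\bf fails} if $\cE$ holds and the items left until
after $T$ contain no point.
On $\cE$ at most $m+3k$ cells are reserved.
So on $\cE$ we have $W\le2m\nu/q$ unless the search fails, and $W\le2\nu$
unless $T$ has no point.
Hence
\[
   \E_\tau(W1_\cE) \le 2m\nu/q + 2\nu\Pr\nolimits_\tau(\text{failure})
   + q^2\nu e^{-d} ,
\]
and it suffices to show that failure has probability $O(\beta)$.

First consider a false alarm, that is, one that could name a scenario other
than $\tau$.
A signature of another scenario contains at most $k\le r$ havens of $\tau$,
and its base and signature points have total mass at most
$(m+\kappa r)/q\le q^{-3/4}$.
The probability that it has $2r$ of these points is at most $q^{-3r/2}$.
There are at most $2q^r$ signatures, so a false alarm has probability at
most $2q^{-r/2}\le\beta$.

Next, failure requires that each haven has at most one haven point, since a
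second one would be left in a reserved cell.
This has probability $(1+M)^{hk}e^{-hkM}$.
Independently, the number of cells of a signature of $\tau$ that receive a
signature point is binomial with mean at least $\kappa/2$.
It is less than $3r$ with probability at most
$e^{-\kappa/16}\le(1+M)^{-k}$, by the lower tail bound
$e^{-\delta^2\lambda/2}$.
So the probability of failing with such a deficient signature is at most
$2\beta$.

In the remaining cases, the havens of $\tau$ are reserved as soon as a block
of $\cK$ has been inspected.
We claim that, unless $\cA$ is a single region, some block of $\cA$ is then
untouched, except with probability $O(\beta)$.
For (P1) this follows from the order of play.
For (P2), there is no point in $Z_i$, so $y_i$ is set to $0$.
For (P3), the regions have their base distribution, and skipping hides
nothing from the player unless two points of a region share a cell.
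So the clause is satisfied except with probability
$e^{-cd}+m^2/q^2$.
This proves the claim.
Failure now requires that the havens in one block of $\cA$ have no haven
points, and that the other havens have at most one each.
This has probability at most $h\beta$.

Finally suppose that $\cA$ is a single region.
The inspections made in it before the alarm lie in a fraction at most $1/d$
of its places, and these places are chosen independently of the haven
points.
Failure requires that each haven has at most one haven point in those
places and none elsewhere.
This has probability at most $(e^{-M}(1+M/d))^k\le2\beta$.

\medskip
\emph{The lower bound.}
Suppose that $\psi$ is not satisfiable, and fix any search.
Let $\sigma$ be the first time that a prohibition is violated, if this
happens no later than the time when $F$ becomes lit.

Under $\Pr_0$ the search yields a randomized strategy for the game.
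The player simulates the items outside the regions, gives $y_i$ the value of
whichever of $G_i^0$, $G_i^1$ is lit first, and resigns rather than commit a
violation.
If $\sigma$ does not exist, then by (P1) all the bits are set, in order,
before $F$ is lit, and the first rule is obeyed.
By (P2) the second rule is obeyed, and by (P3) the formula $\Phi$ is
satisfied.
So by Lemma~\ref{l game}(ii), $\sigma$ exists with $\Pr_0$-probability at
least $9/10$.

A history $\omega$ up to time $\sigma$ consists of the set $I$ of inspected
items, together with their numbers of points.
Let $N(I)$ be the total number of these points, and let $a_0(I)$ be the base
mass of $I$.
Call $\omega$ {\bf typical} if
\begin{itemize}
\item each lit block $G$ has at least $\theta\mu_G/2$ of these points;
\item no two of them share a cell or an item;
\item $|N(I)-a_0(I)|\le10\sqrt m$.
\end{itemize}
The first $\lceil\theta|G|\rceil$ items inspected in $G$ contain a Poisson
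number of points with mean at least $\theta\mu_G\ge\theta d$.
So the first condition fails with probability $o(1)$.
The second fails with probability $O(m^2/q)$.
The third fails with probability at most $1/100$, because $N(I)-a_0(I)$ is a
stopped martingale of variance at most $m$.
Thus the typical histories have total $\Pr_0$-probability at least $1/2$.

Fix a typical $\omega$, and a prohibition $(\cA,\cK,Z)$ that it violates,
with $|\cA|=h$.
For a scenario $\tau$ of this prohibition, let $\Omega_\tau$ be the event
that $\omega$ occurs and that there are no haven points outside $I$.
Let $s_\tau$ be the mass of signature points in $I$.
Comparing Poisson probabilities, we have
\[
   \frac{\Pr_\tau(\Omega_\tau)}{\Pr_0(\omega)}
   \ge e^{-hkM-s_\tau}\prod_{j\in I\text{ marked}}\frac{a_{j\tau}}{a_{j0}} .
\]
No point has been found in $Z$, so every factor in the product is at least
$1$.
A point in a haven of the block $G$ contributes at least $Mq^2/\mu_G$.
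In each $G\in\cA$, points have been found in at least
$\theta\mu_G/2\ge2k$ cells.
So the proportion of choices of havens in $G$ that lie entirely among these
cells is at least $(\theta\mu_G/(4q^2))^k$.
For fixed havens, the signatures given by the $q$ shifts partition each
block of $\cK$.
As these blocks are not lit, the average of $s_\tau$ over the shifts is at
most $2\theta\kappa$.
By Jensen's inequality and (\ref{e M}), the sum over the scenarios of this
prohibition satisfies
\begin{equation}
\label{e gain}
   \sum_\tau\pi_\tau\frac{\Pr_\tau(\Omega_\tau)}{\Pr_0(\omega)}
   \ge \frac1\beta\, e^{-hkM-2\theta\kappa}(\theta M/4)^{hk} \ge e^k .
\end{equation}

Now condition on $\Omega_\tau$.
The items outside $I$ have independent Poisson numbers of points, each with
mean at most $m/\nu$.
Their total mass $u$ differs from $m-a_0(I)$ by at most
$m_0+2\kappa=\sqrt m$.
At least half of $F$ is uninspected, so $m/4\le u\le2m$.
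Also $|m-N(I)-u|\le11\sqrt m$.
By Stirling's formula, there are exactly $m-N(I)$ points outside $I$ with
probability at least $c/\sqrt m$.
Two of them share an item with probability at most $2m^2/\nu\le2/q$.
The set of the last $\nu/m^2$ items in the search lies outside $I$, and is
determined before any of them is inspected.
So it contains a point with probability at most $1/m$.
Therefore
\[
   \E_\tau(W1_\cE\mid\Omega_\tau)
   \ge \frac\nu{m^2}\left(\frac c{\sqrt m}-\frac2q-\frac1m\right)
   \ge \frac\nu{m^3} .
\]
Different histories up to $\sigma$ are disjoint events.
Summing (\ref{e gain}) over the typical ones, we obtain
$U\ge e^k\nu/(2m^3)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t main}]
Apply Theorem~\ref{t pcp} to $\phi$, and then Lemma~\ref{l enforce}, with
$\log_2N\le d\le C\log N$.
Put $Q=16^m$.
Since $Q\pi_\tau e^{-\lambda_\tau}\ge2^m/L\ge2$, we can compute positive
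integers $c_\tau$ with
\[
   Q\pi_\tau \le c_\tau e^{\lambda_\tau} \le 2Q\pi_\tau .
\]
The hypotheses of Lemma~\ref{l search} then hold with $B=32^m$.
The lengths $t_\tau$ are integers that do not depend upon $\nu$, and
\[
   m^2L \le \log t_L \le Cm^4L .
\]
Take $\nu=\nu_0t_L$.
Then $t_L\le n\le Q\nu$ and $\log\log n\le Ck^2$.
Since $k=O((\log\log N)^2)$, this gives the assertions about the running
time and the sizes.

By (\ref{e poisson}) we have $QU\le V\le2QU$, and so by
Lemma~\ref{l search},
\[
   QU/2 \le \OPT \le 2QU+2Q\nu .
\]
Let $K=4Qd^C\nu$, where $C$ is the constant of Lemma~\ref{l enforce}, taken
to be an integer.
If $\phi$ is satisfiable then $\OPT\le K$.
Otherwise
\[
   \OPT/K \ge e^kd^{-2C}/8 \ge e^{k/2} \ge \exp(c\sqrt{\log\log n}) .
   \qedhere
\]
\end{proof}

\section{Application to Scheduling Policies}

An approximation algorithm in stochastic scheduling is usually asked to
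carry out a good policy, and need not know its expected cost.
Because the lengths in Theorem~\ref{t main} are at most $n$, this task is
hard as well.

\begin{cor}
\label{c policy}
There is a constant $c>0$ with the following property.
Suppose that some algorithm, possibly randomized, runs in quasi-polynomial
time, and schedules every instance with $n$ jobs at expected cost at most
$\exp(c\sqrt{\log\log n})\,\OPT$, for all large $n$.
Then satisfiability of 3-CNF formulae of length $N$ can be decided with
bounded error in time $\exp\exp(O((\log\log N)^4))$.
In particular, the randomized Exponential Time Hypothesis fails.
\end{cor}

\begin{proof}
Let $c$ be half the constant of Theorem~\ref{t main}, put
$R=\exp(c\sqrt{\log\log n})$, and apply the algorithm to the instance
constructed there.
Modify it so that from time $n^2$ onwards it starts a job whenever a machine
is free.
The total length of the jobs is at most $n^2$, so they all finish by time
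$2n^2$.
Thus no completion time is more than doubled, and the cost never exceeds
$2n^3$.
By Chebyshev's inequality, $O(n^6)$ independent simulations determine the
expected cost to within $1$, with probability at least $2/3$.
This expected cost is at most $2RK$ if $\phi$ is satisfiable, and at least
$R^2K$ if it is not.
\end{proof}

Jobs of length zero are only a convenience.
If $1/n$ is added to every length, then the proof of the lower bound in
Lemma~\ref{l search} is unchanged.
The policy used for the upper bound can be imitated by delaying its $i$th
start by $(i-1)/n$, which adds at most $n$ to the cost.

Our instances also have $\E X_j\ge1/n$, and hence $\Delta\le n^2$.
So, under the hypothesis of hardness in Corollary~\ref{c policy}, a
guarantee that depends only upon $\Delta$, as in \cite{msu} and \cite{asv},
cannot be improved to $\exp(o(\sqrt{\log\log\Delta}))$.

We close by noting what has not been proved.
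The reduction takes more than polynomial time, so it does not give hardness
under the assumption $\mathrm P\ne\mathrm{NP}$ alone.
The number of machines tends slowly to infinity, so it says nothing about a
fixed number of machines.
And we do not know whether $\exp(c\sqrt{\log\log n})$ is the true order of
the best factor.

\end{document}
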